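\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{thm1}{Theorem 1}
\newtheorem*{thm2}{Theorem 2}
\newtheorem*{thm3}{Theorem 3}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{rema}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rmP}{\mathrm{P}}
\newcommand{\rmE}{\mathrm{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\e}{\varepsilon}

\title{Consistent coalescents in a spatial continuum:\\ an event-based representation and a classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The spatial $\Lambda$-Fleming-Viot process is built from a Poisson process of reproduction events. We show that this structure is forced. Consider any system of coalescing lineages in $\R^d$ which is Markov, sampling consistent and translation invariant, and whose distinct ancestors have a joint density. We prove a L\'evy--Khintchine formula: the lineages are driven by independent L\'evy motions, a Gaussian flow and Poisson events, and every merger at a distance comes from an event. When lineages are correlated only through their mergers, we obtain a complete classification in every dimension, which is the continuum counterpart of the theorem of Pitman and Sagitov. For $d\geq2$, these systems are exactly the genealogies of spatial $\Lambda$-Fleming-Viot processes with arbitrary offspring profiles and independent migration. On the line there is one more parameter, which plays the role of the Kingman component. In particular, in two or more dimensions, such a system cannot coalesce without multiple mergers of every size. The same is true of every reversible system.
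\end{abstract}

\section{Introduction and motivation}

Felsenstein \cite{Fel75} observed that the classical assumptions of isolation by distance in a continuum contradict each other. The spatial $\Lambda$-Fleming-Viot process (SLFV) of Barton, Etheridge and V\'eber \cite{BEV10} avoids this difficulty by attaching reproduction to regions of space. Events fall according to a Poisson process, and in each of them part of the local population is replaced by the offspring of one parent. V\'eber and Wakolbinger \cite{VW15} regard the configuration of events as a random environment. They construct the process in a fixed environment, record the locations and labels of the parents, and give a look-down representation.

In all this work the environment is a modelling assumption. So is its most visible consequence, the presence of multiple mergers. It is natural to ask whether either can be avoided. Are there other consistent genealogies in the plane? Is there one with binary mergers only? Without space, the corresponding question was settled by Pitman \cite{Pit99} and Sagitov \cite{Sag99}, and by Schweinsberg \cite{Sch00} when mergers may be simultaneous. Every consistent coalescent is then the sum of a Poisson part and a Kingman part.

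Our first aim is to recover the environment from the genealogy alone. Theorem~1 does this under four axioms, with no assumption on the generator, on the regularity of the rates or on their finiteness. It shows in particular that $k$ lineages at $x_1,\ldots,x_k$ jump to $y$ and merge at a rate of the form
$$
\int u(x_1-y)\cdots u(x_k-y)\,\Theta(du)\,dy,
$$
where $\Theta$ is a measure on functions $u:\R^d\to[0,1]$. This is the rate in an SLFV in which a parent at $y$ replaces a fraction $u(x-y)$ of the population at $x$.

Our second aim is a classification. We call a system \emph{single-parent} if two lineages have no common motion until they merge. Theorem~2 puts these systems in bijection with an explicit set of parameters: a L\'evy triplet, the measure $\Theta$, and a rate $\gamma$ of merging on contact. The last one can be nonzero only on the line. The list contains the ball and Gaussian models of \cite{VW15}, the stable genealogies of \cite{BEV13}, Arratia's coalescing Brownian motions \cite{Arr79}, the coalescing stable processes of \cite{Eva97} and the dual of the Wright--Fisher stochastic heat equation \cite{Shi88}.

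Thirdly, Theorem~3 rules out mergers on contact for $d\geq 2$ under a different hypothesis, the reversibility of Lebesgue measure. Under either hypothesis, there is therefore no analogue of Kingman's coalescent in the plane (Corollary~\ref{co:nogo}).

The closest earlier result we know is the classification of $\Lambda$-coalescents with finitely many types by Johnston, Kyprianou and Rogers \cite{JKR23}. There, the Kingman part acts only within a type. Our use of de Finetti's theorem follows \cite{Pit99,Sch00}. Le Jan and Raimond \cite{LR04} associate a flow of kernels with every consistent Feller family, without identifying a Poisson noise behind it. Koepernik \cite{Koe24} classifies Brownian spatial coalescents for a different notion of consistency, suited to populations of random density. Particular models beyond the finite-rate condition of \cite{VW15} are constructed in \cite{BEV13,EK19} and, on a continuum hierarchical group, in \cite{GH26}. The ordering of lineages in Section~\ref{sec:ld} is borrowed from Donnelly and Kurtz \cite{DK99}. To our knowledge, no representation or classification of this kind was available in a continuum.

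Outside the single-parent class, Theorem~1 is only a representation. We do not show there that the characteristics determine the law, except for lineages of finite jump rate, and we do not classify mergers on contact.

Section~\ref{sec:def} contains the axioms and the statements. Theorem~1 is proved in Section~\ref{sec:env}, Theorem~2 in Section~\ref{sec:ld}, and Theorem~3 and the corollary in Section~\ref{sec:rev}.

\section{Spatial coalescents and their sources of randomness}\label{sec:def}

\subsection{The axioms}

Write $[n]=\{1,\ldots,n\}$, and let time run into the past. A \emph{genealogy} of $n$ lineages is a c\`adl\`ag path $(\Pi_t,\xi_t)_{t\geq0}$. Here $\Pi_t$ is a partition of $[n]$ which can only become coarser, and $\xi_t\in(\R^d)^n$ satisfies $\xi^i_t=\xi^j_t$ whenever $i$ and $j$ are in the same block. Let $\tau_{ij}$ be the time at which $i$ and $j$ merge.

A \emph{spatial coalescent} is a measurable family of laws $\rmP_x$, $x\in(\R^d)^n$, $n\geq1$, on genealogies started from singletons at $x$, with the following properties. The first three are required for Lebesgue-a.e.\ $x$.
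\begin{itemize}
\item[(C1)] \emph{Consistency.} For every injection $\iota:[k]\to[n]$, the lineages $\iota(1),\ldots,\iota(k)$ have law $\rmP_{x\circ\iota}$.
\item[(C2)] \emph{Markov property.} For every $t$, given the path up to time $t$, the blocks of $\Pi_t$ evolve according to $\rmP_{x'}$, where $x'$ lists their locations.
\item[(C3)] \emph{Homogeneity.} For a.e.\ $z\in\R^d$, the law $\rmP_{(x_1+z,\ldots,x_n+z)}$ is the translate of $\rmP_x$ by $z$.
\item[(C4)] \emph{Absolute continuity.} If the initial locations have a joint density, then so do the locations of the blocks at any fixed time $t$, on each event $\{\Pi_t=\pi\}$.
\end{itemize}
Property (C4) is noted for the SLFV after Theorem~1 of \cite{VW15}. It makes the other axioms insensitive to null sets of starting points. We identify families which agree for a.e.\ $x$, and we always let the initial locations have a joint density. The filtration $(\cF_t)$ is augmented in the usual way, and a \emph{rate} is the density in time of a compensator.

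By (C3), the law of $\xi-x$ for a single lineage is the same for a.e.\ $x$. By (C1), (C2) and (C4), this is also the conditional law of $\xi^i_{t+\cdot}-\xi^i_t$ given the past of the whole sample. Hence \emph{each lineage is a L\'evy process in the filtration of the whole sample}. We write $(b,A,J)$ for its drift, Gaussian covariance and L\'evy measure, and $\Psi$ for its characteristic exponent.

A merger of two blocks is a \emph{contact merger} if neither of them jumps at that time. The two blocks are then at the same place just before they merge.

\subsection{The event-based representation}

An \emph{event} is a probability kernel $K(x;dv,d\ell)$ from $\R^d$ to $\R^d\times[0,1]$, defined up to a null set of $x$, such that $K(x;\{v\neq0\})>0$ on a set of positive measure. When $K$ is \emph{applied}, each block draws a pair $(v,\ell)$ from $K(x;\cdot)$ independently of the others, where $x$ is its location, and moves to $x+v$. Blocks which obtain the same location and the same label $\ell$ merge. The labels distinguish individuals at one site, as in \cite{BLG03} and \cite[Section~2.3.2]{VW15}. Translations act on events through the variable $x$.

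Let $\cU$ be the set of nonzero measurable functions $u:\R^d\to[0,1]$, modulo null sets, with the Borel structure of the weak-$*$ topology. We call them \emph{profiles}. For kernels and profiles we always use jointly measurable versions. Given a $\sigma$-finite measure $\Theta$ on $\cU$, put
\begin{equation}\label{def:m}
j(v)=\int u(-v)\,\Theta(du),\qquad m_k(x,y)=\int\prod_{i=1}^ku(x_i-y)\,\Theta(du),\qquad c(x_1-x_2)=\int m_2(x,y)\,dy .
\end{equation}
Suppose that $j(v)dv\leq J(dv)$. Every $y$ is at distance at least $|x_1-x_2|/2$ from $x_1$ or from $x_2$, so
\begin{equation}\label{cbound}
c(z)\leq 2J(\{|v|\geq|z|/2\}).
\end{equation}
Also, $\Theta$-a.e.\ $u$ is integrable. The same domination and the continuity of translations in $L^1$ show that, for $k\geq2$ and $f$ bounded and continuous,
\begin{equation}\label{cont}
x\mapsto\int f(y)\,m_k(x,y)\,dy\quad\text{is continuous on configurations of distinct points.}
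\end{equation}

\begin{thm1}
Consider a spatial coalescent on $\R^d$, $d\geq1$. There exist a continuous positive definite function $C:\R^d\to\R^{d\times d}$ with $C(0)\leq A$, a L\'evy measure $J_0$, and a translation invariant $\sigma$-finite measure $\Gamma$ on events, such that the following hold for every sample size.
\begin{itemize}
\item[(i)] The continuous martingale parts of two distinct blocks at $x$ and $x'$ have covariation $C(x-x')\,dt$.
\item[(ii)] The jumps, and the mergers which accompany them, occur at the following rates. Each block jumps by $v$ on its own at rate $J_0(dv)$, and the event $K$ is applied at rate $\Gamma(dK)$. Applications which move no block are ignored.
\item[(iii)] All other mergers are contact mergers.
\end{itemize}
Moreover, there is a $\sigma$-finite measure $\Theta$ on $\cU$ with $j(v)dv\leq J(dv)$ such that any $k\geq2$ distinct blocks at $x_1,\ldots,x_k$ jump to $y$ and merge at rate $m_k(x,y)\,dy$.
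\end{thm1}

\begin{rema}
The characteristics in (i) are those of a common Gaussian velocity field with covariance $C$, plus independent Brownian motions with covariance $A-C(0)$. By the representation theorem quoted in Section~\ref{subs:rules}, (ii) means that on an extension of the probability space the joint jumps are driven by a Poisson environment of intensity $dt\otimes\Gamma$.

Suppose that the lineages are compound Poisson processes, as in \cite{VW15}. A contact merger would then require two blocks to share a location during a time interval, which (C4) forbids. The genealogy is thus a pure jump process with bounded rates, and $(J_0,\Gamma)$ determines its law.
\end{rema}

\subsection{Models with a single parent}

A spatial coalescent is \emph{single-parent} if, strictly before $\tau_{ij}$, the lineages $i$ and $j$ have no common jump and their continuous martingale parts have zero covariation. This replaces Pitman's assumption that mergers are not simultaneous.

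We say that \emph{lineages can meet} if
\begin{equation}\label{meet}
d=1\quad\text{and}\quad\int_\R\frac{d\theta}{1+\mathrm{Re}\,\Psi(\theta)}<\infty.
\end{equation}
A parameter set $(b,A,J,\Theta,\gamma)$ is \emph{admissible} if:
\begin{itemize}
\item $(b,A,J)$ is a L\'evy triplet, and $\Theta$ is a $\sigma$-finite measure on $\cU$ with $j(v)dv\leq J(dv)$;
\item $\gamma=0$ if lineages cannot meet;
\item $\gamma\in[0,\infty]$ if they can, with $\gamma=\infty$ if $c$ is not locally integrable.
\end{itemize}
To such a set we attach the following properties.
\begin{itemize}
\item[(P1)] Each lineage is a L\'evy process with triplet $(b,A,J)$ in the filtration of the sample.
\item[(P2)] The genealogy is single-parent.
\item[(P3)] Any $k\geq2$ distinct blocks at $x_1,\ldots,x_k$ jump to $y$ and merge at rate $m_k(x,y)\,dy$.
\item[(P4)] If $\gamma=0$, there are no contact mergers. If $0<\gamma<\infty$, the contact merger of $i$ and $j$ has compensator $\gamma L^{ij}$, where $L^{ij}$ is the local time at $0$ of $\xi^i-\xi^j$, stopped at $\tau_{ij}$. If $\gamma=\infty$, distinct blocks never share a location.
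\end{itemize}
Local times are normalised as occupation densities. Their existence is explained in Section~\ref{subs:contact}.

\begin{thm2}
Let $d\geq1$. For every admissible parameter set there is a unique spatial coalescent satisfying (P1)--(P4). Conversely, every single-parent spatial coalescent arises in this way from exactly one admissible parameter set.
\end{thm2}

When $\gamma=0$, these are the genealogies of the following population model. Individuals migrate independently, with jump measure $J(dv)-j(v)dv$ along their ancestral lines. At rate $dy\,\Theta(du)$, a parent at $y$ replaces a fraction $u(x-y)$ of the population at each site $x$.

In the ball model of \cite{VW15}, there is no independent migration, and $\Theta$ is the image of
$$
\frac{\ind_{\{|z|\leq r\}}}{\mathrm{Vol}(\mathbb B(0,r))}\,dz\,\mu(dr)\,\nu_r(du_0)\qquad\text{under}\qquad(z,r,u_0)\mapsto u_0\ind_{\mathbb B(z,r)} .
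$$
The integrability condition of that paper says that $j$ is integrable. Note that the environment singled out by the genealogy includes the locations of the parents, like the extended environment of \cite[Section~2.3.1]{VW15}.

Finally, let $Y=\xi^1-\xi^2$, and let $S_t(y,dy')$ be the probability that $\tau_{12}>t$ and $Y_t\in dy'$, given $Y_0=y$. We call a spatial coalescent \emph{reversible} if the measure $dy\,S_t(y,dy')$ is symmetric for every $t$. The ball model is reversible, and so is its variant with several parents.

\begin{thm3}
A reversible spatial coalescent in dimension $d\geq2$ has no contact mergers.
\end{thm3}

\begin{coro}\label{co:nogo}
Let $d\geq2$. Consider a single-parent or reversible spatial coalescent in which mergers have positive probability. Then the lineages have jumps, and for every $k\geq 2$ there is a positive probability that $k$ lineages merge in one step. If $d=2$ and $\sigma^2=\frac12\big(\mathrm{tr}A+\int|v|^2J(dv)\big)$, then
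\begin{equation}\label{nbhd}
\int_{\R^2}c(z)\,dz\leq4\pi\sigma^2 .
\end{equation}
\end{coro}

Since $1/\int c$ is an effective population density, \eqref{nbhd} is a universal lower bound on Wright's neighbourhood size.

\section{Recovering the environment}\label{sec:env}

\noindent\textbf{Proof of Theorem 1.} The idea is that a lineage cannot jump faster because other lineages have been sampled. All joint rates are therefore dominated by $J$. This yields their existence, and it allows us to apply de Finetti's theorem to them.

\medskip
\emph{Construction of the rates.} Let $V_n$ be the set of pairs $(v,\pi)$, where $v\in(\R^d)^n\setminus\{0\}$ and $\pi$ is a partition of $[n]$. A \emph{test function} is a bounded continuous function on $V_n$ which vanishes when $|v|$ is small. For $\e>0$, define a measure $R^\e_n(x,\cdot)$ on $V_n$ by
$$
R_n^\e(x,F)=\frac1\e\,\rmE_x\Big[\sum_{s\leq\e,\ \Delta\xi_s\neq0}F(\Delta\xi_s,\Pi_s)\Big].
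$$
The L\'evy property, (C1) and (C3) give, for a.e.\ $x$:
\begin{itemize}
\item[(a)] on $\{v_i\neq0\}$, the image of $R^\e_n(x,\cdot)$ under $v_i$ is $J$;
\item[(b)] for an injection $\iota:[k]\to[n]$, the image of $R_n^\e(x,\cdot)$ on $\{v\circ\iota\neq0\}$ under restriction to $\iota$ is $R^\e_k(x\circ\iota,\cdot)$;
\item[(c)] $R_n^\e(x,\cdot)$ is unchanged by a.e.\ common translation of the $x_i$.
\end{itemize}
By (a), $R^\e_n(\cdot,F)$ is bounded uniformly in $\e$ for every test function $F$, and the mass of $\{|v|>r\}$ is uniformly small for large $r$. We can thus choose a sequence $\e\to0$ along which, for all $n$, the measures $dx\,R_n^\e(x,\cdot)$ converge vaguely. The limit has the form $dx\,R_n(x,\cdot)$, and
\begin{equation}\label{weak}
R^\e_n(\cdot,F)\longrightarrow R_n(\cdot,F)\quad\text{weak-$*$ in $L^\infty$, for every test function $F$.}
\end{equation}
A test function on $V_k$ composed with a restriction is a test function on $V_n$. Hence (a)--(c) hold for $R_n$. In addition, for a.e.\ $x$:
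\begin{itemize}
\item[(d)] $R_n(x,\cdot)$ is carried by those $(v,\pi)$ for which $x_i+v_i=x_j+v_j$ whenever $i\sim_\pi j$.
\end{itemize}
To see this, put $D(x,v,\pi)=1\wedge\max_{i\sim_\pi j}|x_i+v_i-x_j-v_j|$. Then $D(x,\Delta\xi_s,\Pi_s)$ is at most the predictable quantity $H_s=1\wedge2\max_i|\xi^i_{s-}-x_i|$. For a test function $F\geq0$, the compensation formula bounds $R_n^\e(x,FD)$ by a constant times $\e^{-1}\int_0^\e\rmE_x[H_s]\,ds$, which tends to $0$. Since $D$ is continuous, (d) follows.

\medskip
\emph{Identification of the compensator.} For a state $(\pi,\xi)$ with $k$ blocks at locations $x'$, write $R(\pi,\xi;\cdot)$ for $R_k(x',\cdot)$, read as a measure on $V_n$. Define $R^\e(\pi,\xi;\cdot)$ likewise. Fix a test function $F$ and put $G_t=\sum_{s\leq t,\,\Delta\xi_s\neq0}F(\Delta\xi_s,\Pi_s)$. Then $\rmE|G_t-G_s|$ is at most a constant times $|t-s|$. Let $s<t$, and let $Z$ be a bounded function of the path up to time $s$. We have
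\begin{align}
\rmE[Z(G_t-G_s)]&=\lim_{\e\to0}\int_s^t\frac1\e\,\rmE[Z(G_{r+\e}-G_r)]\,dr\nonumber\\
&=\lim_{\e\to0}\int_s^t\rmE[Z\,R^\e(\Pi_r,\xi_r;F)]\,dr=\int_s^t\rmE[Z\,R(\Pi_r,\xi_r;F)]\,dr.\label{comp}
\end{align}
The second equality is (C2). The third follows from \eqref{weak}, because by (C4) the functions $R^\e_k(\cdot,F)$ are integrated against a fixed element of $L^1$. Thus $R$ gives the rates of the jumps and of the mergers which accompany them. A merger at a time without jumps is a contact merger, so (iii) will follow from (ii).

\medskip
\emph{The measure $\Gamma$.} If $J=0$, take $J_0$, $\Gamma$ and $\Theta$ to be zero. Otherwise, let $p(x)$ be the probability density proportional to $e^{-|x|}$, and put $w(v)=1\wedge|v|^2$. In $R_n(x,\cdot)$, give independent uniform labels to the blocks of $\pi$, and let $\ell_i$ be the label of the block containing $i$. Call the resulting measure $\tilde R_n(x;dv,d\ell)$, and write $e_i=(x_i,v_i,\ell_i)$. By (a) and (b), the measures
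$$
w(v_1)\,\tilde R_n(x;dv,d\ell)\prod_{i=1}^np(x_i)\,dx_i
$$
are finite and consistent. They define a finite measure $Q$ on sequences $(e_i)_{i\geq1}$, for which we use probabilistic language. By (b):
\begin{itemize}
\item the $x_i$, $i\geq2$, are i.i.d.\ with density $p$ and independent of $e_1$;
\item $Q$ is invariant under the finite permutations which fix $1$;
\item $w(v_2)Q$ is invariant under the exchange of $e_1$ and $e_2$.
\end{itemize}
By de Finetti's theorem, the empirical measures of $(e_i)_{i\geq2}$ converge to a random measure $\eta$, and given $(e_1,\eta)$ these variables are i.i.d.\ with law $\eta$. The first marginal of $\eta$ has density $p$. Hence $\eta=p(x)dx\,K(x;dv,d\ell)$ for a random kernel $K$. Put $W(K)=\eta(w)$, so that $K$ is an event exactly when $W(K)>0$.

The kernel $K$ is a function of $(e_i)_{i\geq3}$. The third property therefore gives, for bounded measurable $f$ and $h$,
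$$
Q\big[f(e_1)W(K)h(K)\big]=Q\big[f(e_1)w(v_2)h(K)\big]=Q\big[f(e_2)w(v_2)h(K)\big]=Q\big[\eta(wf)h(K)\big].
$$
On $\{W>0\}$, the conditional law of $e_1$ given $K$ is thus $w\eta/W$. Define
$$
\Gamma(dK)=\ind_{\{W(K)>0\}}\,\frac{Q(K\in dK)}{W(K)} .
$$
This measure is $\sigma$-finite, since $\int W\,d\Gamma<\infty$. On $\{W>0\}$, the distribution of $(e_1,\ldots,e_n)$ under $Q$ is $w(v_1)\int\Gamma(dK)\,\eta^{\otimes n}$.

On $\{W=0\}$ we have $v_i=0$ for all $i\geq2$. The points $x_1+v_1,x_2,x_3,\ldots$ are a.s.\ distinct, so by (d) all the blocks are singletons. Define $J_0(x,dv)$ by
$$
p(x)w(v)J_0(x,dv)\,dx=Q(x_1\in dx,\,v_1\in dv,\,W=0).
$$
We have shown that, for a.e.\ $x$ and on $\{v_1\neq0\}$,
\begin{equation}\label{LK}
\tilde R_n(x;\cdot)=\int\Gamma(dK)\,K(x_1;\cdot)\otimes\cdots\otimes K(x_n;\cdot)+\sum_{i=1}^nJ_0^{(i)}(x_i,\cdot).
\end{equation}
In the $i$-th term of the sum, lineage $i$ alone jumps, at rate $J_0(x_i,dv)$, and the labels are independent and uniform. By (b), the identity holds on each set $\{v_i\neq0\}$, hence on $\{v\neq0\}$. By (d), equal labels imply equal values of $x+v$. The first term therefore describes the application of $K$.

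\medskip
\emph{Translation invariance.} Let $f_1,\ldots,f_n\geq0$ be functions of $(x,v,\ell)$, with $f_1$ and $f_2$ vanishing on $\{v=0\}$. By \eqref{LK},
$$
\int\Gamma(dK)\prod_{i=1}^n\int f_i(x,v,\ell)\,K(x;dv,d\ell)\,dx=\int dx\int\prod_{i=1}^nf_i(x_i,v_i,\ell_i)\,\tilde R_n(x;dv,d\ell).
$$
By (c), the left-hand side is unchanged if $\Gamma$ is replaced by a translate $\Gamma'$. Take $f_1=f_2=pw$, and $f_i=pg_i$ with $g_i$ bounded for $i\geq3$. We find that $W^2\Gamma$ and $W^2\Gamma'$ are finite and give the same integral to all products $\prod_i\eta(g_i)$. Hence they are equal, and $\Gamma=\Gamma'$. For $n=1$, \eqref{LK} and (a) now show that $J_0(x,\cdot)$ is a.e.\ equal to a fixed measure $J_0\leq J$. This proves (ii) and (iii).

\medskip
\emph{The measure $\Theta$.} For an event $K$, let $(y_q,\ell_q)_q$ be the atoms of the image of $\eta$ under $(x,v,\ell)\mapsto(x+v,\ell)$. These are the parents of the event. Their profiles are
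$$
u_q(a)=K\big(y_q+a;\{(-a,\ell_q)\}\big).
$$
For a.e.\ configuration, blocks merge in the event exactly when they choose the same atom. The measure $\int\Gamma(dK)\sum_q\delta_{(y_q,u_q)}$ on $\R^d\times\cU$ is invariant under translations of $y$. The function $\int p(y+a)w(a)u(a)\,da$ has integral at most $\int W\,d\Gamma$ against it. Since $p(y+a)\geq p(y)e^{-|a|}$, the measure becomes finite on sets with $y$ bounded after multiplication by the positive function
\begin{equation}\label{def:h}
h_0(u)=\int e^{-|a|}w(a)u(a)\,da .
\end{equation}
It therefore factorises as $dy\otimes\Theta(du)$, with $\Theta$ $\sigma$-finite. The formula for the merger rates now follows from \eqref{LK}. The jumps of one lineage to a parent have rate $j(v)dv$, so $j(v)dv\leq J(dv)$.

\medskip
\emph{The Gaussian part.} Let $[\xi^1,\xi^2]^c$ be the continuous part of the quadratic covariation. It is a functional of the two paths, and it is Lipschitz in time by the Kunita--Watanabe inequality. Thus $\e^{-1}\rmE_x[\xi^1,\xi^2]^c_\e$ is a uniformly bounded function of $x_1-x_2$. Let $C$ be a weak-$*$ limit point as $\e\to0$. The computation \eqref{comp} shows that
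$$
[\xi^i,\xi^j]^c_t-\int_0^t\Big(C(\xi^i_s-\xi^j_s)\ind_{\{s<\tau_{ij}\}}+A\ind_{\{s\geq\tau_{ij}\}}\Big)ds
$$
is a martingale. It is continuous and of finite variation, so it vanishes.

For a.e.\ $x$, the matrix with diagonal blocks $A$ and off-diagonal blocks $C(x_i-x_j)$ is nonnegative definite, because this property survives averaging and weak-$*$ limits. Test it against the vectors $\theta(x_i)$, where the $x_i$ are i.i.d.\ with density $p$ and $\theta$ is a bounded vector field, and let $n\to\infty$. This shows that $C$ is positive definite in the integral sense. It therefore agrees a.e.\ with a continuous positive definite function, and by (C4) we may use that version. The case $n=2$ gives $C(z)+C(-z)\leq2A$, and so $C(0)\leq A$. \hfill$\Box$

\section{A look-down construction of single-parent coalescents}\label{sec:ld}

We build the genealogy from independent L\'evy processes by changing finitely many of their jumps. We then show that every single-parent genealogy has this form.

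\subsection{The particle system}\label{subs:rules}

Fix $(b,A,J,\Theta)$ with $j(v)dv\leq J(dv)$, and a sample size $n$. The \emph{noise} consists of independent Brownian motions $B^i$ with covariance $A$, and independent Poisson measures $N^i$, $i\in[n]$. The points $(s,v,u,U)$ of $N^i$ lie in $\R_+\times\R^d\times(\cU\cup\{0\})\times[0,1]^n$ and have intensity
$$
ds\otimes\Big[\big(J(dv)-j(v)dv\big)\delta_0(du)+u(-v)\,dv\,\Theta(du)\Big]\otimes dU .
$$
The noise is independent of the initial locations. Let $X^i$ be the L\'evy process with triplet $(b,A,J)$ built from $B^i$ and the marks $v$ of $N^i$.

The \emph{leader} of a block is its smallest element. The \emph{rules} are as follows. The block with leader $i$ follows the increments of $X^i$. At a point $(s,v,u,U)$ of $N^i$, it proposes the destination $y=\xi^i_{s-}+v$ and the set
$$
I=\{i\}\cup\big\{\text{leaders }k\neq i:\ U_k<u(\xi^k_{s-}-y)\big\}.
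$$
\begin{itemize}
\item If $I=\{i\}$, the block jumps to $y$.
\item If $|I|\geq2$ and $i=\min I$, all the blocks in $I$ jump to $y$ and merge.
\item If $|I|\geq2$ and $i\neq\min I$, the jump is cancelled and nothing happens.
\end{itemize}
The last two cases are called \emph{interactions}. Let the leaders be at locations $(x_k)$, and let $|I|\geq2$. Every member of $I$ proposes $(I,y)$ at the same rate $\lambda_I(y)\,dy$, where
$$
\lambda_I(y)=\int\prod_{k\in I}u(x_k-y)\prod_{k\notin I}\big(1-u(x_k-y)\big)\,\Theta(du)
$$
and the products run over leaders. This has three consequences.
\begin{itemize}
\item[(R1)] The set $I$ merges at $y$ at rate $\lambda_I(y)dy$. Block $i$ jumps alone to $y$ at rate $J(dy-x_i)-\sum_{I\ni i,\,|I|\geq2}\lambda_I(y)dy$. In particular, the jumps of every block have total rate $J$.
\item[(R2)] The rate of interactions is at most $n\sum_{k<l}c(x_k-x_l)$.
\item[(R3)] The rate of interactions is at most $n$ times the rate of mergers. There are fewer than $n$ mergers, so the expected number of interactions is at most $n^2$.
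\end{itemize}

We use the following theorem \cite[Theorem~II.7.4]{IW89}. Suppose that the rate of a point process is the image of a fixed $\sigma$-finite measure $\nu$ on a standard Borel space under a predictable map, which may discard points. Then, on an extension of the filtered space, the point process is the image under that map of a Poisson measure of intensity $ds\otimes\nu$.

\begin{lemma}\label{lem:rep}
Suppose that a genealogy satisfies (C4) and (P1)--(P3) in some filtration. Then, on an extension, there is a noise independent of $\cF_0$ for which the genealogy follows the rules, apart from its contact mergers. The expected number of interactions is at most $n^2$.
\end{lemma}

\noindent\textbf{Proof of Lemma~\ref{lem:rep}.} Each lineage jumps at rate $J$, and $J$ has countably many atoms. By (C4) and the compensation formula, the following therefore holds a.s.\ at every jump time: distinct blocks have distinct locations just before the jump, and no block lands on the previous location of another. Together with (P2), this shows that each jump consists of one set $I$ of blocks moving to one point and merging.

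For $|I|\geq2$, the rate of this transition is $\lambda_I(y)dy$, by (P3) and inclusion--exclusion. The rates of the solitary jumps then follow from (P1). These are the rates (R1), so the theorem above provides the measures $N^i$. The bound (R3) applies to them.

Let $B^i$ be the continuous martingale part of $\xi^i$ for as long as $i$ is a leader, and continue it by an independent Brownian motion. By (P2) and L\'evy's characterisation, the $B^i$ are independent Brownian motions. Brownian motions and Poisson measures in a common filtration are independent of each other and of $\cF_0$ \cite[Theorem~II.6.3]{IW89}.

While $i$ is a leader, $\xi^i-\xi^i_0$ and $X^i$ have the same triplet and the same continuous martingale part. Their jumps agree except at the finitely many interactions. Write both L\'evy--It\^o decompositions with the jumps smaller than $\delta$ removed. The compensating terms are identical and cancel. Letting $\delta\to0$, we see that the two processes differ exactly by the cancelled jumps. \hfill$\Box$

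\medskip
We need two facts from \cite{Kes69,Bre71}. A L\'evy process in dimension at least $2$ has a range of zero Lebesgue measure. A symmetric L\'evy process on $\R$ with exponent $\psi$ has a null range if $\int d\theta/(1+\psi(\theta))=\infty$. Adding the countably many left limits does not affect this. Note that $X^k-X^l$ is symmetric, with exponent $2\,\mathrm{Re}\,\Psi$.

\begin{lemma}\label{lem:sep}
Let each path $\xi^i_0+X^i$ be modified by cancelling a finite set of its jumps, chosen in any measurable way.
\begin{itemize}
\item[(a)] At a fixed time, the modified locations have a joint density.
\item[(b)] If lineages cannot meet, then a.s.\ the distance between any two modified paths is bounded below on bounded time intervals.
\item[(c)] In all cases, a.s.\ there is no time at which two different pairs of modified paths have coinciding left limits.
\end{itemize}
\end{lemma}

\noindent\textbf{Proof of Lemma~\ref{lem:sep}.} Condition on the noise. Then the initial locations still have a density, and the set $\mathcal D_i$ of finite sums of jumps of $X^i$ is a fixed countable set. The $i$-th modified path lies in $\xi^i_0+X^i_t-\mathcal D_i$. A countable union of translates of a null set is null, which proves (a).

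For (b), a.s.\ $\xi_0^l-\xi_0^k$ avoids all translates, by elements of $\mathcal D_l-\mathcal D_k$, of the range of $X^k-X^l$ with its left limits. On a bounded time interval this range is compact, and only finitely many translates are used. For (c), apply the same argument to $(X^k-X^l,X^{k'}-X^{l'})$, which is a L\'evy process in dimension $2d\geq2$. \hfill$\Box$

\subsection{Mergers on contact}\label{subs:contact}

Suppose that \eqref{meet} holds. We call a process with the law of $X^1-X^2$, from any starting point, a \emph{free difference}. The following facts can be found in \cite[Chapters~II and~V]{Ber96}. A free difference has a bounded, continuous and even $1$-resolvent density $g$. It has a continuous local time $L$ at $0$, which starts to grow as soon as $0$ is hit. If $T_0$ is the hitting time of $0$, then
$$
\rmE_y\int_0^\infty e^{-t}\,dL_t=g(y)=g(0)\,\rmE_y\big[e^{-T_0}\big].
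$$
In the setting of Lemma~\ref{lem:rep}, the process $\xi^i-\xi^j$ follows a free difference between successive interactions, until time $\tau_{ij}$. Indeed, a change of leader only switches from one $X^k$ to another at a stopping time. Adding the local times of these finitely many pieces defines $L^{ij}$.

\begin{lemma}\label{lem:gamma}
Every single-parent spatial coalescent satisfies (P1)--(P4) for some admissible parameter set.
\end{lemma}

\noindent\textbf{Proof of Lemma~\ref{lem:gamma}.} Theorem~1 gives $\Theta$ and (P1)--(P3), so Lemma~\ref{lem:rep} applies. If lineages cannot meet, Lemma~\ref{lem:sep}(b) excludes contact mergers, and we take $\gamma=0$.

Now assume \eqref{meet}. Fix $i\neq j$ in a sample of any size, and write $Y=\xi^i-\xi^j$, $\tau=\tau_{ij}$ and $L=L^{ij}$. Let $\kappa=\tau$ if the two lineages merge on contact, and $\kappa=\infty$ otherwise. Fix $s\geq0$ and a bounded function $Z\geq0$ of the path of the sample up to time $s$. We first show that the measure
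$$
\rmE\Big[Z\int_{s\wedge\tau}^\tau e^{-r}\ind_{\{Y_r\in dy\}}\,dr\Big]
$$
has a bounded continuous density $\rho$ satisfying
\begin{equation}\label{rho0}
\rho(0)=\rmE\Big[Z\int_s^\infty e^{-r}\,dL_r\Big].
\end{equation}
Let $s_0=s$, let $s_1<s_2<\cdots$ be the later interaction times, and put $t_q=s_{q+1}\wedge\tau$. On $\{s_q<\tau\}$, the process $Y$ agrees on $[s_q,t_q)$ with a free difference $Y^q$. By the strong Markov property of $Y^q$, a density is
$$
\rho(y)=\sum_{q\geq0}\rmE\Big[Z\ind_{\{s_q<\tau\}}\Big(e^{-s_q}g(y-Y^q_{s_q})-e^{-t_q}g(y-Y^q_{t_q})\Big)\Big],
$$
and the same computation gives \eqref{rho0}. The expected number of nonzero terms is finite. Hence $\rho$ is bounded and continuous.

Let $\mu_\e(dy)$ be $\e^{-1}dy$ times the probability that two lineages with initial difference $y$ merge on contact by time $\e$. Let $f_1\geq f_2\geq\cdots\geq0$ be continuous functions, with $f_k(0)=1$ and $f_k$ supported in $[-1/k,1/k]$. By (C1), (C2) and (C4),
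$$
\int\rho f_k\,d\mu_\e=\rmE\Big[\frac Z\e\int_s^\infty e^{-r}f_k(Y_r)\ind_{\{r<\kappa\leq r+\e\}}\,dr\Big].
$$
Since $Y_{\kappa-}=0$ on $\{\kappa<\infty\}$, the right-hand side tends to $\rmE[Ze^{-\kappa};\kappa>s]$ as $\e\to0$.

Choose a sequence $\e\to0$ along which $\mu_\e(f_k)$ converges to some $\gamma_k\in[0,\infty]$ for every $k$, and let $\gamma=\lim_k\gamma_k$. This number depends only on the law of two lineages. If $\gamma<\infty$, the continuity of $\rho$ gives
$$
\rmE[Ze^{-\kappa};\kappa>s]=\gamma\rho(0)=\gamma\,\rmE\Big[Z\int_s^\infty e^{-r}\,dL_r\Big].
$$
As $s$ and $Z$ are arbitrary, $\gamma L$ is the compensator of $\ind_{\{\kappa\leq t\}}$.

In the remaining cases take $s=0$ and $Z=1$. If $\gamma=\infty$, the finiteness of the limit forces $\rho(0)=0$. If $c$ is not locally integrable, we also have $\rho(0)=0$. Indeed, $\int c\rho\leq1$ by (P3), and $c$ is bounded away from the origin by \eqref{cbound}. In both cases $L$ vanishes identically. Local time grows as soon as $0$ is hit, so $Y$ does not hit $0$ before $\tau$. Thus (P4) holds with $\gamma=\infty$. \hfill$\Box$

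\subsection{The classification}

\noindent\textbf{Proof of Theorem 2.} Fix an admissible parameter set. We complete the rules as follows.
\begin{itemize}
\item If $\gamma=\infty$, blocks merge as soon as they share a location.
\item If $0<\gamma<\infty$, let $(e_{kl})_{k<l}$ be standard exponential variables, independent of each other, of the noise and of the initial locations. Let $\hat L^{kl}$ be the local time accumulated by $k$ and $l$ while both are leaders. Their blocks merge when $\gamma\hat L^{kl}$ reaches $e_{kl}$.
\end{itemize}

\emph{Construction.} We proceed from one interaction or merger to the next. In between, the leaders follow the processes $X^i$. The next step occurs after a positive time, because along these paths the rate in (R2) is locally integrable in time:
\begin{itemize}
\item if lineages cannot meet, this follows from \eqref{cbound} and Lemma~\ref{lem:sep}(b);
\item if they can meet and $\gamma<\infty$, it holds because $c$ is locally integrable, $c$ is bounded away from the origin, and $g$ is bounded;
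\item if $\gamma=\infty$, the blocks start each step at distinct locations, and \eqref{cbound} applies until two of them meet.
\end{itemize}
The bound (R3), applied up to the $q$-th step for every $q$, shows that there are finitely many steps in total. The genealogy is therefore defined for all times.

A leader follows its own process $X^i$ with finitely many jumps cancelled, so (C4) follows from Lemma~\ref{lem:sep}(a). Properties (P2), (P3) and (P4) are immediate from the completed rules and (R1).

For (P1), consider the process whose increments are those of $X^k$ while $k$ is the leader of the block containing $i$. It is a L\'evy process with triplet $(b,A,J)$ in the filtration of the sample. The lineage $\xi^i$ differs from it by finitely many jumps, and by (R1) the jumps of $\xi^i$ also have rate $J$. So $\xi^i$ has a L\'evy--It\^o decomposition with the same triplet, which is (P1).

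\medskip
\emph{Uniqueness in law.} Take any genealogy satisfying (C4) and (P1)--(P4) in some filtration, and let the noise be given by Lemma~\ref{lem:rep}. If $\gamma\in\{0,\infty\}$, the genealogy follows the completed rules. By induction over its finitely many steps, it coincides with the genealogy constructed above.

Let $0<\gamma<\infty$. We must produce the variables $e_{kl}$. Let $\kappa_{kl}$ be the time at which $k$ and $l$, both being leaders, merge on contact, and let $\kappa_{kl}=\infty$ if this never happens. By (P4), its compensator is $\gamma\hat L^{kl}$. With new independent standard exponential variables $e'_{kl}$, put
$$
e_{kl}=\gamma\hat L^{kl}_\infty+e'_{kl}\ind_{\{\kappa_{kl}=\infty\}} .
$$
The set of times $t$ such that $\hat L^{kl}$ is constant on some interval $(t-\delta,t]$ is predictable and $d\hat L^{kl}$-null. It therefore a.s.\ does not contain $\kappa_{kl}$. Hence $\kappa_{kl}$ is the first time at which $\gamma\hat L^{kl}$ reaches $e_{kl}$.

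For $\theta_{kl}\geq0$, the process
$$
M^{kl}_t=(1+\theta_{kl})^{\ind_{\{\kappa_{kl}\leq t\}}}\exp\big(-\theta_{kl}\gamma\hat L^{kl}_t\big)
$$
is a bounded martingale of finite variation. By Lemma~\ref{lem:sep}(c), these martingales have no common jumps. Let $H$ be a bounded function of the noise and of $\cF_0$. The martingale $\rmE[H|\cF_t]$ jumps only at points of the $N^i$. By (C4), distinct blocks have distinct locations just before such points, so it has no jump in common with any $M^{kl}$. The product of all these martingales is thus a martingale. Integrating out the $e'_{kl}$, we obtain
$$
\rmE\Big[H\prod_{k<l}(1+\theta_{kl})e^{-\theta_{kl}e_{kl}}\Big]=\rmE\Big[H\prod_{k<l}M^{kl}_\infty\Big]=\rmE[H].
$$
So the $e_{kl}$ are independent standard exponential variables, independent of the noise and of $\cF_0$. The genealogy again coincides with the constructed one.

\medskip
\emph{The axioms.} By Fubini's theorem, the construction defines $\rmP_x$ for a.e.\ $x$. We have already checked (C4), and (C3) is clear. Property (C2) follows from the independence of the increments of the noise, the lack of memory of the $e_{kl}$, and (C4). Any subsample, in any order, satisfies (C4) and (P1)--(P4) in the filtration of the full sample. Uniqueness in law then gives (C1). This proves the first assertion of the theorem.

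\medskip
\emph{Uniqueness of the parameters.} By Lemma~\ref{lem:gamma}, it remains to show that the law determines the parameters. The triplet is that of a single lineage.

Start $k\geq 2$ lineages from a strictly positive density. By the uniqueness of compensators, the function in \eqref{cont} is determined almost everywhere for the occupation measure of the lineages before their first merger. This measure has full support, since paths are right-continuous. By continuity, the function is determined at all configurations of distinct points. Hence $m_k$ is determined a.e.\ for every $k\geq2$.

With $h_0$ as in \eqref{def:h}, we thus know the integrals $\int h_0(u)^2\prod_i\big(\int uf_i\big)\,\Theta(du)$ for all finite families $f_i\in L^1$. The measure $h_0^2\Theta$ is finite, and $\cU\cup\{0\}$ is compact and metrisable. By the Stone--Weierstrass theorem, these integrals determine $\Theta$.

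Finally, $\gamma$ is prescribed unless lineages can meet and $c$ is locally integrable. In that case, for a free difference started at $y$, we have $T_0\to0$ in probability as $y\to0$. Moreover, for all $r>0$,
$$
\rmE_y\int_0^\delta c(Y_s)\,ds\leq r\delta+e^\delta g(0)\int(c-r)_+,
$$
so the left-hand side tends to $0$ with $\delta$, uniformly in $y$. Two lineages started close together therefore meet before any interaction with high probability. It follows that $\rmE[L^{12}_\infty]>0$ if $\gamma<\infty$, and then $\gamma$ is the probability of a contact merger divided by $\rmE[L^{12}_\infty]$. If $\gamma=\infty$, then $L^{12}=0$. So $\gamma$ is determined as well. \hfill$\Box$

\section{Multiple mergers in two or more dimensions}\label{sec:rev}

\noindent\textbf{Proof of Theorem 3.} By consistency it is enough to treat two lineages. We bound the capacity of a small ball for a discrete skeleton of $Y$. Fix $\delta\in(0,1/2]$ and a small $\e>0$. The kernel
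$$
S=S_\delta+(1-S_\delta1)\,\mathrm{Id}
$$
is Markov and symmetric with respect to Lebesgue measure, and it dominates $S_\delta$. Let $T$ be the first time at which the $S$-chain is in $\mathbb B=\mathbb B(0,\e)$, and put $G(y)=\rmE_y[(1-\delta)^T]$.

The function $\phi=G-(1-\delta)SG$ satisfies $0\leq\phi\leq\ind_{\mathbb B}$. Since $G=\sum_k(1-\delta)^kS^k\phi$, we have $\int\phi=\delta\int G$. Consider the nonnegative symmetric form $\mathcal E(f,f')=\int f\,\big(f'-(1-\delta)Sf'\big)$ on $L^2$. If $f=1$ on $\mathbb B$, then $\mathcal E(f,G)=\int\phi=\mathcal E(G,G)$. By the Cauchy--Schwarz inequality, $\mathcal E(G,G)\leq\mathcal E(f,f)$. Therefore
\begin{equation}\label{cap}
\int G\leq\int f^2+\frac1{2\delta}\iint\big(f(y)-f(y')\big)^2\,dy\,S_\delta(y,dy').
\end{equation}

Let $f$ be equal to $1$ on $\mathbb B$, to $0$ outside $\mathbb B(0,\sqrt\e)$, and affine in $\log|y|$ in between. Then
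$$
\big(f(y)-f(y')\big)^2\leq\big(1\wedge|y-y'|^2\big)\big(h(y)+h(y')\big),
$$
where
$$
h(y)=\ind_{\{|y|\leq\sqrt\e\}}\Big(1+\frac4{(|y|\vee\e)^2\log^2(1/\e)}\Big).
$$
For $d\geq2$ we have $\int f^2\leq\int h\leq C_1/\log(1/\e)$. Each lineage is a L\'evy process, so $\int(1\wedge|y-y'|^2)\,S_\delta(y,dy')\leq C_2\delta$ for a.e.\ $y$. Using the symmetry of $S_\delta$ in \eqref{cap}, we get $\int G\leq C_3/\log(1/\e)$, with $C_3$ independent of $\delta$ and $\e$. Since $S\geq S_\delta$ and $(1-\delta)^{-t/\delta}\leq e^{2t}$,
$$
\int\rmP\big(|Y_{k\delta}|\leq\e\text{ for some }k\text{ with }k\delta\leq t\text{ and }k\delta<\tau_{12}\,\big|\,Y_0=y\big)\,dy\leq\frac{C_3\,e^{2t}}{\log(1/\e)} .
$$
If the lineages merge on contact by time $t$, then $Y_{\tau_{12}-}=0$, and the event above occurs for all small $\delta$. Apply Fatou's lemma as $\delta\to0$, and then let $\e\to0$. Contact mergers thus have probability zero for a.e.\ $y$. \hfill$\Box$

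\medskip
\noindent\textbf{Proof of Corollary~\ref{co:nogo}.} By Theorem~2 or Theorem~3, there are no contact mergers. So the measure $\Theta$ of Theorem~1 is nonzero, and hence $J\neq0$. For every $k\geq2$,
$$
\iint m_k(x,y)\,dy\,dx_2\cdots dx_k=\int\Big(\int u\Big)^k\,\Theta(du)>0 .
$$
By \eqref{cont}, the rate at which $k$ blocks merge in one step is positive on a nonempty open set of configurations. Lineages started in this set stay in it, unmerged, for a positive time. Such mergers therefore have positive probability.

Now let $d=2$. Among profiles with a given integral, $\int|a|^2u(a)\,da$ is smallest for the indicator of a disc centred at $0$. This gives $(\int u)^2\leq2\pi\int|a|^2u(a)\,da$, and so
$$
\int c=\int\Big(\int u\Big)^2\Theta(du)\leq2\pi\int|v|^2j(v)\,dv\leq4\pi\sigma^2 .
$$
Equality holds when $A=0$, $J(dv)=j(v)dv$, and every parent replaces the whole population of a disc centred on itself. \hfill$\Box$

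\begin{thebibliography}{99}
\bibitem{Arr79} R. Arratia. \emph{Coalescing Brownian motions on the line}. PhD thesis, University of Wisconsin, 1979.
\bibitem{BEV10} N.H. Barton, A.M. Etheridge and A. V\'eber. A new model for evolution in a spatial continuum. \emph{Electron. J. Probab.} 15 (2010), 162--216.
\bibitem{BEV13} N. Berestycki, A.M. Etheridge and A. V\'eber. Large scale behaviour of the spatial $\Lambda$-Fleming-Viot process. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 49 (2013), 374--401.
\bibitem{Ber96} J. Bertoin. \emph{L\'evy Processes}. Cambridge University Press, 1996.
\bibitem{BLG03} J. Bertoin and J.-F. Le Gall. Stochastic flows associated to coalescent processes. \emph{Probab. Theory Related Fields} 126 (2003), 261--288.
\bibitem{Bre71} J. Bretagnolle. R\'esultats de Kesten sur les processus \`a accroissements ind\'ependants. \emph{S\'eminaire de Probabilit\'es V} (1971), 21--36.
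\bibitem{DK99} P. Donnelly and T.G. Kurtz. Particle representations for measure-valued population models. \emph{Ann. Probab.} 27 (1999), 166--205.
\bibitem{EK19} A.M. Etheridge and T.G. Kurtz. Genealogical constructions of population models. \emph{Ann. Probab.} 47 (2019), 1827--1910.
\bibitem{Eva97} S.N. Evans. Coalescing Markov labelled partitions and a continuous sites genetics model with infinitely many types. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 33 (1997), 339--358.
\bibitem{Fel75} J. Felsenstein. A pain in the torus: some difficulties with models of isolation by distance. \emph{Amer. Nat.} 109 (1975), 359--368.
\bibitem{GH26} A. Greven and F. den Hollander. Continuum hierarchical Cannings process, I and II. arXiv:2611.12641 and arXiv:2611.17017, 2026.
\bibitem{IW89} N. Ikeda and S. Watanabe. \emph{Stochastic Differential Equations and Diffusion Processes}, 2nd ed. North-Holland, 1989.
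\bibitem{JKR23} S.G.G. Johnston, A. Kyprianou and T. Rogers. Multitype $\Lambda$-coalescents. \emph{Ann. Appl. Probab.} 33 (2023).
\bibitem{Kes69} H. Kesten. Hitting probabilities of single points for processes with stationary independent increments. \emph{Mem. Amer. Math. Soc.} 93 (1969).
\bibitem{Koe24} P. Koepernik. The Brownian spatial coalescent. Preprint, 2024.
\bibitem{LR04} Y. Le Jan and O. Raimond. Flows, coalescence and noise. \emph{Ann. Probab.} 32 (2004), 1247--1315.
\bibitem{Pit99} J. Pitman. Coalescents with multiple collisions. \emph{Ann. Probab.} 27 (1999), 1870--1902.
\bibitem{Sag99} S. Sagitov. The general coalescent with asynchronous mergers of ancestral lines. \emph{J. Appl. Probab.} 36 (1999), 1116--1125.
\bibitem{Sch00} J. Schweinsberg. Coalescents with simultaneous multiple collisions. \emph{Electron. J. Probab.} 5 (2000), no. 12.
\bibitem{Shi88} T. Shiga. Stepping stone models in population genetics and population dynamics. In \emph{Stochastic Processes in Physics and Engineering}, Reidel, 1988, 345--355.
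\bibitem{VW15} A. V\'eber and A. Wakolbinger. The spatial Lambda-Fleming-Viot process: an event-based construction and a lookdown representation. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 51 (2015), 570--598.
\end{thebibliography}

\end{document}
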